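\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
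\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\twobar}{/\!\!/}

\title{Moduli of log symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global Torelli theorem for polarized log symplectic manifolds, a class which
contains projective hyperk\"ahler manifolds, Looijenga pairs and compactified elliptic
hypertoric varieties. Their moduli spaces are Zariski open subsets of arithmetic quotients
of mixed Shimura domains. We also characterize elliptic hypertoric varieties inside this
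class by their first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

Hypertoric varieties come in three kinds: additive, multiplicative and elliptic. Each is the
reduction of a product of symplectic surfaces by a torus $\rK\cong(\C^\times)^k$, at a value
$\beta$ of a moment map whose target is
\[
\C^k,\qquad (\C^\times)^k\qquad\text{or}\qquad E_\tau^k,\quad E_\tau=\C/\langle1,\tau\rangle.
\]
The elliptic ones, $\fM^\tau_u(\alpha,\beta)$, were introduced by Leung and Zheng \cite{LZ22}
through an explicit construction. In the additive case the parameter $\beta$ has an intrinsic
meaning. It is the class of the symplectic form, and every conical symplectic resolution has a
universal deformation parametrized by this class \cite{KV00,Nam11}. That theory depends on a
contracting $\C^\times$-action, which elliptic hypertoric varieties do not have. What they have
instead is a compactification on which the symplectic form has logarithmic poles
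(Proposition \ref{prop:compactify}).

A \emph{log symplectic manifold} is a projective manifold $Y$ with a simple normal crossing
divisor $D$ which admits a nondegenerate form
\[
\sigma\in H^0(Y,\Omega^2_Y(\log D)).
\]
We write $U=Y\setminus D$. The examples with $D=0$ include projective hyperk\"ahler manifolds.
Those with $D\neq0$ include surfaces with a normal crossing anticanonical divisor, certain
blow-ups of Hilbert schemes, varieties of cluster type, and components of good degenerations of
hyperk\"ahler manifolds; see \cite{Har20}.

Small deformations of a log symplectic manifold are determined by the class
$[\sigma]\in H^2(U,\C)$; see \cite{KV00,MPS20} for local Torelli theorems. The global question
is whether this class determines the manifold. For hyperk\"ahler manifolds the answer is
Verbitsky's theorem \cite{Ver13,Mar11}, which was extended to compact singular varieties in
\cite{BL18}. For rational surfaces it is due to Looijenga and Gross--Hacking--Keel when $D$ is
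a cycle \cite{Loo81,GHK15}; for smooth $D$ see \cite[Appendix A]{LL22}. These proofs rest on
twistor lines, on the Beauville--Bogomolov form, or on the classification of surfaces, and none
of these tools is at hand for a general log symplectic manifold. In the neighbouring setting of
log Calabi--Yau threefolds, a generic Torelli theorem for a special class was proved in
\cite{Lut24}.

This paper has two aims. The first is to answer the global question in every dimension.

\begin{theorem}[Theorem \ref{thm:torelli}]\label{intro:torelli}
Let $(Y,D)$ and $(Y',D')$ be polarized log symplectic manifolds with forms $\sigma$ and
$\sigma'$. Let $\varphi:H^2(U',\C)\to H^2(U,\C)$ be parallel transport along a path in a
polarized family. If
\[
\varphi[\sigma']=[\sigma],
\]
then $\varphi$ is induced by an isomorphism $(Y,D,\sigma)\cong(Y',D',\sigma')$ which preserves
the polarizations.
\end{theorem}

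Nothing is assumed about $b_1(U)$, $b_2(U)$ or the weight of $\sigma$. The residues of $\sigma$
and the pure Hodge structures $\gr^WH^*(U)$ may vary along the path. This allows us to describe
the whole moduli space.

\begin{theorem}[Corollary \ref{cor:moduli}]\label{intro:moduli}
The monodromy group $\Gamma_0$ of a deformation class of polarized log symplectic manifolds is
arithmetic. The period map identifies the set of isomorphism classes in the deformation class
with a dense Zariski open subset of $\Gamma_0\backslash\bD$, where $\bD$ is a mixed Shimura
domain.
\end{theorem}

For example, suppose that $D\ne0$ and that $\sigma$ spans $H^0(\Omega^2_Y(\log D))$. Then there
are only two possibilities (Corollary \ref{cor:dichotomy}). Up to a finite group,
$\Gamma_0\backslash\bD$ is a torus $(\C^\times)^k$, or it is a family over a modular curve with
fibres isogenous to $E_\tau^k$. So the multiplicative and elliptic parameter spaces of
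hypertoric geometry reappear without any torus action.

The second aim is to locate elliptic hypertoric varieties, and moment maps valued in elliptic
curves, within this class.

\begin{theorem}[Theorem \ref{thm:albanese}]\label{intro:albanese}
Let $(Y,D)$ be a log symplectic manifold with $\chi(U)\ne0$. The Albanese map of $U$ is a moment
map for a torus action, and its target is isogenous to a product of elliptic curves and copies
of $\C^\times$. We have $b_1(U)\le\dim U$. If equality holds, then a finite \'etale cover of $U$
is isomorphic in codimension one to a twist of a product of elliptic hypertoric varieties.
\end{theorem}

Theorem \ref{intro:albanese} is proved in Section \ref{sec:logsymp}. In Section
\ref{sec:period} we show that the period map is a submersion to a simply connected domain $\bD$.
It could still fail to be injective in two ways: the moduli space could be non-separated, or
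the period map could branch over a divisor in $\bD$ where the manifolds degenerate. Section
\ref{sec:degen} excludes both. As in \cite{KLSV18} we pass to a minimal model of the
degeneration. The main point is that its special fibre, which may be reducible, carries a flow
which rotates the base of the family, and that the time-$\log\zeta$ map of this flow extends to
the whole family whenever the periods are invariant under $t\mapsto\zeta t$. Theorems
\ref{intro:torelli} and \ref{intro:moduli} are proved in Section \ref{sec:torelli}. The known
cases listed above are not used. The results which we quote from Hodge theory and deformation
theory are stated in Appendix \ref{sec:appendix}.

\section{Log symplectic manifolds}\label{sec:logsymp}

In this section we fix our definitions, compactify elliptic hypertoric varieties, and prove
Theorem \ref{intro:albanese}.

\subsection{Definitions and first properties}

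\begin{defn}
A log symplectic manifold is a pair $(Y,D)$, where $Y$ is a connected projective manifold of
dimension $2n$ and $D=D_1+\dots+D_r$ is a simple normal crossing (snc) divisor, such that some
$\sigma\in H^0(\Omega^2_Y(\log D))$ has $\sigma^n$ generating $\Omega^{2n}_Y(\log D)$
everywhere. Such a $\sigma$ is a log symplectic form. A polarization is the class
$\ell\in H^2(Y,\Q)$ of an ample line bundle.
\end{defn}

The components of $D$ are ordered, and isomorphisms preserve the order. A \emph{family} is a
smooth proper map to a reduced complex space, with a relative snc divisor, whose fibres are log
symplectic manifolds. It is \emph{polarized} if the fibres carry a locally constant
polarization.

By \cite{Del71}, global logarithmic forms are closed, and
$H^q(\Omega^p_Y(\log D))=\gr_F^pH^{p+q}(U,\C)$. The form $\sigma$ identifies $T_Y(-\log D)$ with
$\Omega^1_Y(\log D)$. By linear algebra it also gives isomorphisms
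\begin{equation}\label{eq:lefschetz}
\sigma^j:\gr_F^{n-j}H^i(U,\C)\xrightarrow{\ \sim\ }\gr_F^{n+j}H^{i+2j}(U,\C).
\end{equation}
The following observation is due to Harder \cite[\S2]{Har20}.

\begin{lemma}\label{lem:harder}
The Hodge filtration of $H^*(U,\C)$ is determined by the ring structure and the line
$\C[\sigma]$.
\end{lemma}

\begin{proof}
Multiplication by $[\sigma]$ maps $F^p$ to $F^{p+2}$ and satisfies \eqref{eq:lefschetz}. Up to
indexing, $F$ is therefore the weight filtration of this nilpotent operator.
\end{proof}

\begin{lemma}\label{lem:aut}
The group $\rA=\Aut^0(Y,D)$ is a semi-abelian variety, and $\sigma$ identifies its Lie algebra
$\fa$ with $H^0(\Omega^1_Y(\log D))$. The identity component of the stabilizer of a point $y$ is
a torus, and it acts faithfully on $T_yY$.
\end{lemma}

\begin{proof}
We have $\fa=H^0(T_Y(-\log D))$. For $v,w\in\fa$ the forms $\iota_v\sigma$ and $\iota_w\sigma$
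are closed and $\sigma(v,w)$ is constant. Hence
$\iota_{[v,w]}\sigma=\pm d(\sigma(v,w))=0$, and $\rA$ is commutative. If $\rA$ contained
$\mathbb G_a$, then $U$ would be covered by affine lines, which is impossible because
$K_Y+D\sim0$. A stabilizer acts faithfully on a jet space, so it is affine, and its identity
component is a torus. A torus action is linearizable at a fixed point.
\end{proof}

\subsection{Elliptic hypertoric varieties}

We recall the construction of \cite{LZ22}. The surface $X_\vartheta$ is the hypersurface
$zw=\vartheta(x)$ in the total space of $\cO\oplus\cO(e)$ over $E_\tau$, where $\vartheta$
vanishes at the origin $e$. Its symplectic form is $d\log z\wedge dx$ up to sign, and
$\C^\times$ acts on $(z,w)$ with weights $(1,-1)$. Let $u=\{u_1,\dots,u_l\}$ be primitive vectors
which span the cocharacter lattice $\fa_\Z$ of an $n$-dimensional torus $\rA$. They define
\[
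1\longrightarrow\rK\longrightarrow\rT=(\C^\times)^l\longrightarrow\rA\longrightarrow1
\]
and a moment map $\mu_\rK:X_\vartheta^l\to E_\tau^l\to E_\tau^k$, where $k=l-n$. One sets
\[
\fM^\tau_u(\alpha,\beta)=\mu_\rK^{-1}(\beta)\twobar_\alpha\rK .
\]
The moment map for $\rA$ takes values in $E_\tau\otimes\fa_\Z^\vee$ and has $n$-dimensional
fibres. It is an $\rA$-torsor away from the hypersurfaces $\langle x,u_i\rangle=\beta_i$, where
the constants $\beta_i$ are determined by $\beta$ up to a translation of $x$. If $u$ is
unimodular and $\alpha$ is generic, then $\fM^\tau_u(\alpha,\beta)$ is smooth and connected, its
$\rA$-fixed locus is finite and nonempty, and its fundamental group is $\Z^{2n}$
\cite[\S3.3]{LZ22}. In particular $\chi>0$ and $b_1=2n$.

\begin{prop}\label{prop:compactify}
If $u$ is unimodular and $\alpha$ is generic, then $\fM^\tau_u(\alpha,\beta)=Y\setminus D$ for a
log symplectic manifold $(Y,D)$, and its symplectic form is a log symplectic form.
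\end{prop}

\begin{proof}
Let $\overline X$ be the blow-up of $E_\tau\times\bP^1_z$ at $(e,0)$. Then $X_\vartheta$ is the
complement of the strict transforms of $z=0$ and $z=\infty$, and $d\log z\wedge dx$ is a log
symplectic form. The group $\C^\times$ acts freely outside its fixed locus, which consists of
these two curves and the point $z=w=0$. For any integers $a<0<b$ there is a linearized ample
bundle whose weights are $a$ and $b$ on the curves and $0$ at the point. The moment image of an
orbit closure is then $\{a\}$ or $\{b\}$ on the boundary, and $[a,b]$, $[a,0]$, $[0,b]$ or
$\{0\}$ in $X_\vartheta$.

Choose such bundles on the factors of $\overline X^l$, with generic $a_i\ll0\ll b_i$. A point is
semistable for $\rK$ if $\alpha$ lies in the projection to $\mathfrak k_\R^\vee$ of the product
of its $l$ intervals. On $X_\vartheta^l$ this condition does not change if we replace $a_i,b_i$
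by $-\infty,+\infty$, so it is the stability condition which defines
$\fM^\tau_u(\alpha,\beta)$. By genericity every semistable point is stable. Its stabilizer is
the intersection of $\rK$ with a coordinate subtorus. This group is connected by unimodularity,
and so it is trivial.

Thus the vector fields of $\rK$ are pointwise independent in the log tangent bundle of the
stable locus, and so the components of $d\mu_\rK$ are independent in the log cotangent bundle.
This means that $\mu_\rK$ is a submersion on each boundary stratum. Hence
$Y=\mu_\rK^{-1}(\beta)\twobar\rK$, formed in $\overline X^l$, is a projective manifold with snc
boundary. Its log tangent bundle is $\mathfrak k^\perp/\mathfrak k$, on which the reduced form
is nondegenerate.
\end{proof}

\subsection{The Albanese map as a moment map}

Let $\mu:U\to B$ be the Albanese map. Here $B$ is a semi-abelian variety, and $\mu^*$ identifies
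its invariant one-forms with $H^0(\Omega^1_Y(\log D))$. By Lemma \ref{lem:aut}, $B$ and
$\rA=\Aut^0(Y,D)$ have the same dimension $q$, and there is a unique invariant
$\fa^\vee$-valued one-form $\eta$ on $B$ with
\begin{equation}\label{eq:moment}
\sigma(v,-)=\langle\mu^*\eta,v\rangle,\qquad v\in\fa .
\end{equation}
This is the equation which defines e-moment maps in \cite{LZ22}. If a torus $\rA$ acts on the
fibres of a map $\fM\to B$, then a \emph{twist} of $\fM$ is a variety
$(\fM\times_B\mathcal P)/\rA$, where $\mathcal P\to B$ is an $\rA$-torsor.

\begin{theorem}\label{thm:albanese}
Let $(Y,D)$ be a log symplectic manifold of dimension $2n$ with $\chi(U)\neq0$.
\begin{enumerate}
\item $\rA$ is a torus of dimension $q\le n$, the map $\mu$ is $\rA$-invariant, and $B$ is
isogenous to a product of one-dimensional groups.
\item We have $b_1(U)\le2n$. If equality holds, then a finite \'etale cover of $U$ is
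equivariantly isomorphic in codimension one to a twist of a product of elliptic hypertoric
varieties.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The maximal compact subgroup of $\rA$ is a Zariski dense compact torus, so
$\chi(U^\rA)=\chi(U)\neq0$. Let $y\in U$ be a fixed point. By Lemma \ref{lem:aut}, $\rA$ is a
torus in $\mathrm{Sp}(T_yU)$, so $q\le n$. It acts on $B$ by translations which fix $\mu(y)$, so
$\mu$ is invariant.

Choose $q$ independent weights $\chi_1,\dots,\chi_q$ of $T_yU$. Let $u_i\in\fa_\Z$ be primitive
and orthogonal to $\chi_j$ for $j\neq i$. Let $F_i$ be the component through $y$ of the fixed
locus of $u_i$. It is symplectic and its general $\rA$-orbit has dimension $q-1$. By
\eqref{eq:moment}, the closure of $\mu(F_i)$ is a hypersurface on which
$\langle\eta,u_i\rangle$ vanishes. It is therefore a translate of a subgroup $B_i$ with Lie
algebra $u_i^\perp$, and $B\to\prod B/B_i$ is an isogeny.

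(2) We have $b_1(U)=q+h^0(\Omega^1_Y)\le2q\le2n$. Suppose that equality holds. Then $q=n$, the
group $B$ is an abelian variety, and $\mu$ extends to $Y$. The weights of $T_yU$ are
$\pm\chi_i$, so $u_1,\dots,u_n$ is a basis of $\fa_\Z$ and $F_i$ has codimension two. Since $U$
has logarithmic Kodaira dimension zero, $\mu$ is dominant with irreducible general fibre
\cite{Kaw81}. A faithful torus action is generically free. Hence $Y$ is equivariantly birational
to $B\times\rA$, and by \eqref{eq:moment}, $\sigma^n$ is an invariant volume form on
$B\times\rA$.

The valuation of an invariant prime divisor of $Y$ is determined by its restriction to $\C(B)$
and by its values on characters, which form a vector $v\in\fa_\Z$. If the restriction is
trivial, then $\sigma^n$ has a pole along the divisor. Otherwise the restriction is
$c\cdot\mathrm{ord}_H$, for a divisor $H$ over $B$ of discrepancy $a\geq0$, and $\sigma^n$
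vanishes to order $c(1+a)-1$. As $\sigma^n$ has no zeros, $c=1$ and $H$ is a divisor on $B$. So
the invariant divisors which dominate $B$ are the components of $D$, and those of $U$ are
described by finite nonempty sets $V_H\subset\fa_\Z$, one for each prime divisor $H\subset B$.

Over the local ring of $H$, the variety $Y$ is a regular proper toric scheme. It is given by a
polyhedral decomposition of $\fa_\R$ with vertex set $V_H$ \cite{KKMS73}, whose vertices are
connected by bounded edges. By regularity, each bounded edge is a primitive vector $u$. The
corresponding codimension two subvariety meets $U$, dominates $H$ and is fixed by $u$. By
\eqref{eq:moment}, $\langle\eta,u\rangle$ vanishes on $H$. So $H$ is a translate of a subgroup,
and it determines $u$ up to sign. Therefore
\begin{equation}\label{eq:chain}
V_H=\{v_H,\ v_H+u_H,\ \dots,\ v_H+m_Hu_H\}
\end{equation}
for some $m_H\ge0$. The subvarieties $F_i$ show that each $\pm u_i$ occurs among the $u_H$ with
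$m_H>0$.

Let $L_i\subset\C$ be the period lattice of $\langle\eta,u_i\rangle$. Then $H_1(B,\Z)$ has
finite index in $\prod L_i$. If $m_H>0$ and $u_H=\sum c_iu_i$, then $\sum c_iL_i$ is discrete,
so the $L_i$ with $c_i\ne0$ are commensurable. Group the indices $i$ by commensurability, and
choose a small common sublattice in each group. After the corresponding \'etale base change,
\[
\fa_\Z=\bigoplus_j\fa_{j,\Z},\qquad B=\prod_jE_{\tau_j}\otimes\fa_{j,\Z}^\vee ,
\]
each $u_H$ with $m_H>0$ lies in one summand, and $H$ has an equation
$\langle x,u_H\rangle=\beta_H$.

Let $\fM$ be the product of the elliptic hypertoric varieties defined by these hypersurfaces,
with $u_H$ repeated $m_H$ times and with generic $\alpha$. Over the generic point of $H$ it is
the product of a torus and the minimal resolution of $zw=h^{m_H}$, where $h$ is an equation of
$H$. Its moment map is equidimensional with generic fibre $\rA$. So its invariant divisors are
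given by the sets \eqref{eq:chain}, with other vectors $v'_H$ in place of $v_H$. The divisor
$\sum(v_H-v'_H)H$ defines an $\rA$-torsor. The twist of $\fM$ by this torsor shares an invariant
open subset with $U$ and has the same invariant divisors.
\end{proof}

\section{The period map}\label{sec:period}

In this section we fix a deformation class of polarized log symplectic manifolds, and show that
its period map is dominant.

\subsection{The parameter space}

By Matsusaka's theorem there is an integer $m$, divisible by the order of the torsion of
$H^2(Y,\Z)$, such that on each member of the class every line bundle with Chern class $m\ell$ is
very ample and has no higher cohomology. Let $S_0$ be the scheme which parametrizes the members
$(Y,D_1,\dots,D_r)$ together with an embedding into $\bP^N$ by the complete linear system of
such a bundle. The existence of a log symplectic form is an open condition, because
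$h^0(\Omega^2_Y(\log D))$ is locally constant. So $S_0$ is open in a flag Hilbert scheme.

By \ref{app:btt}, $S_0$ is smooth, and the image of its Kodaira--Spencer map is
\begin{equation}\label{eq:KS}
\{\theta\in H^1(T_Y(-\log D))\mid\iota_\theta\ell=0\text{ in }H^2(\cO_Y)\}.
\end{equation}
A path in a polarized family lifts locally to $S_0$. The local lifts can be joined, because
$\Pic^0(Y)$ and $\mathrm{PGL}_{N+1}$ are connected. Hence $S_0$ is connected, and every
polarized parallel transport operator comes from a path in $S_0$.

\subsection{The period domain}

Let $\sH=H^*(U,\Q)$ at a base point, with Hodge filtration $F$. Let
$\Gamma_0\subset\mathrm{GL}(\sH)$ be the monodromy group of $S_0$. Let $G$ be the identity
component of its Zariski closure, $G_u$ the unipotent radical and $\fg$ the Lie algebra. The
group $G$ acts by ring automorphisms and fixes the restriction of $\ell$ to $U$. We set
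\[
\bD=G(\R)^+G_u(\C)\cdot F .
\]
By \ref{app:domain}, this is a simply connected complex manifold. Let $\widetilde S\to S_0$ be
the connected Galois cover with group $\Gamma_0$. Over $\widetilde S$ the cohomology of each
fibre is identified with $\sH$, and we have a period map
\[
p:\widetilde S\longrightarrow\bD .
\]

\begin{prop}\label{prop:submersion}
The map $p$ is a submersion.
\end{prop}

\begin{proof}
Let $\widetilde S^\sigma$ be the manifold of pairs $(s,\sigma)$, where $s\in\widetilde S$ and
$\sigma$ is a log symplectic form on the fibre. Since $F^{2n+1}=0$, the map
$(s,\sigma)\mapsto[\sigma]$ takes values in the affine scheme
\[
Q=\{a\in\sH^2_\C\mid a^{n+1}=0,\ a^n\ell=0\}.
\]
Let $b$ be a Zariski tangent vector of $Q$ at $[\sigma]$, so that $\sigma^nb=0$ and
$\sigma^{n-1}b\ell=0$. By \eqref{eq:lefschetz}, the first equation gives $b\in F^1$. Hence
$b\equiv\iota_\theta\sigma$ modulo $F^2$, for some $\theta\in H^1(T_Y(-\log D))$. In
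$H^2(\Omega_Y^{2n}(\log D))$ we then have
\[
0=n\,\sigma^{n-1}b\,\ell=\iota_\theta(\sigma^n)\,\ell=\pm\,\sigma^n\,\iota_\theta\ell .
\]
So $\theta$ lies in \eqref{eq:KS}. It follows that $\widetilde S^\sigma\to Q$ is surjective on
tangent spaces. Thus $Q$ is smooth at $[\sigma]$ and this map is a submersion.

The group $G(\C)$ preserves $Q$. For $v\in\fg_\C$, the arc $\exp(\epsilon v)[\sigma]$ therefore
lifts to $\widetilde S^\sigma$. By Lemma \ref{lem:harder}, the Hodge filtration along the lift
is $\exp(\epsilon v)p(s)$. These arcs give all tangent vectors of $\bD$ at $p(s)$.
\end{proof}

Griffiths transversality now gives $F^{-1}\fg_\C=\fg_\C$. So $\fg$ has only the Hodge types
\[
(-1,1),\ (0,0),\ (1,-1),\qquad(-1,0),\ (0,-1),\qquad(-1,-1),
\]
and $\bD$ is a bundle of affine spaces over a Hermitian symmetric domain. This is what we mean
by a \emph{mixed Shimura domain}.

Let $\cM\supset\bD$ be the classifying space of graded-polarized mixed Hodge structures on
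$\sH$, and let $\Gamma_1$ be a neat arithmetic group acting on it. Choose a normal subgroup
$\Gamma\subset\Gamma_0$ of finite index which lies in $\Gamma_1\cap G(\R)^+$. Set
$S=\Gamma\backslash\widetilde S$ and $P=\Gamma\backslash\bD$.

\begin{corollary}\label{cor:algebraic}
$P$ is a smooth quasi-projective variety, $S\to P$ is a smooth morphism, and $\Gamma$ is an
arithmetic subgroup of $G$.
\end{corollary}

\begin{proof}
By \ref{app:bbt}, the period map extends to a proper map $S^+\to\Gamma_1\backslash\cM$. By
\ref{app:domain}, this map factors through $P$. The map $S^+\to P$ is proper and its image has
interior, so it is surjective. Hence the immersion $P\to\Gamma_1\backslash\cM$ is proper. In
particular $P$ is the image of $S^+$ in $\Gamma\backslash\cM$, which is algebraic by
\ref{app:bbt}. Moreover $P\to\Gamma_1\backslash\cM$ has finite fibres. Since
$\Gamma_1\cap G(\R)^+$ acts freely on $\bD$, it contains $\Gamma$ with finite index.
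\end{proof}

\section{Degenerations}\label{sec:degen}

In this section we prove two results on families over a disc $\Delta$ with coordinate $t$. We
write $\Delta^*=\Delta\setminus0$ and shrink $\Delta$ when convenient. We use the absolute and
relative log de Rham complexes $\cA$ and $\cK$ of Appendix \ref{sec:appendix}.

\subsection{Uniqueness of smooth limits}

When $D\neq0$, an isomorphism of polarized families over $\Delta^*$ need not extend to $\Delta$.
The next proposition shows that automorphisms are the only cause of this.

\begin{prop}\label{prop:separated}
Let $(\cY,\cD)$ and $(\cY',\cD')$ be polarized families over $\Delta$. Let
$\phi:\cY\dashrightarrow\cY'$ be a bimeromorphic map which is an isomorphism of polarized
families over $\Delta^*$. Then there is an isomorphism $\psi$ of polarized families over
$\Delta$ such that $\phi_t^{-1}\psi_t\in\Aut^0(Y_t,D_t)$ for $t\ne0$.
\end{prop}

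\begin{proof}
Choose a relative log symplectic form $\sigma$ on $\cY$, and an snc model $\cW$ which dominates
$\cY$ and $\cY'$. By \ref{app:models}, the three models have the same relative log forms. So
$\sigma$ is a relative log form on $\cY'$, and $\sigma^n$ generates the module of relative log
volume forms. Hence $\sigma$ is nondegenerate on $\cY'$ as well, and $\sigma^n\wedge d\log t$
has a pole along $Y_0'$.

Thus $Y'_0$ is a log canonical place of the snc pair $(\cY,\cD+Y_0)$, and its valuation $v'$ is
monomial. Its centre is a stratum $\Sigma$, given in local coordinates $(t,z,x)$ by
$t=z_1=\dots=z_c=0$. We have $v'(t)=1$ and $v'(z_i)=w_i>0$. The functions $t$, $z_i/t^{w_i}$ and
$x$ are coordinates at a general point of $Y_0'$.

The form $\sigma|_{Y_0}\in H^0(\Omega^2_{Y_0}(\log D_0))$ has a natural image $\widetilde\sigma$
in $\cA^2_\cY|_{Y_0}$, and this is the lift of $\sigma$ which is killed by $t\partial_t$. Define
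$\widetilde\sigma'$ on $Y_0'$ in the same way. On the scheme-theoretic fibre $W_0$ both forms
lift $\sigma$, so
\[
\widetilde\sigma-\widetilde\sigma'=d\log t\wedge\nu,\qquad
\nu\in H^0(W_0,\cK^1_\cW|_{W_0})=H^0(\Omega^1_{Y_0}(\log D_0)).
\]
The last equality is again \ref{app:models}. Along $Y_0'$, the form $\widetilde\sigma'$ is killed
by $t\partial_t+\sum w_iz_i\partial_{z_i}$. We contract with this vector field, and find that
the global log vector field $e$ on $Y_0$ defined by $\iota_e\sigma=\nu$ satisfies
\[
e|_\Sigma=\sum w_iz_i\partial_{z_i}\quad\text{in }T_{Y_0}(-\log D_0)|_\Sigma .
\]
So $e$ vanishes on $\Sigma$ as a vector field, with integer eigenvalues. By Lemma
\ref{lem:aut}, $\exp(2\pi ie)=1$.

The dimension of $H^0(T_{Y_t}(-\log D_t))$ is constant. So the groups $\Aut^0(Y_t,D_t)$ form a
smooth commutative group over $\Delta$, whose exponential map is a local isomorphism. Therefore
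$e$ extends to a relative log vector field with $\exp(2\pi ie)=1$. It generates an action
$\lambda$ of $\C^\times$ on $(\cY,\cD)$ over $\Delta$. By averaging over the circle, we may
assume that $z_i$ has weight $w_i$ and that $x$ has weight zero. In particular $\lambda$ has
fixed points on every fibre. So it is linear in a relative projective embedding, and
$y\mapsto\lambda(t)y$ is a bimeromorphic self-map of $\cY$. In coordinates it is
\[
(t,z,x)\longmapsto(t,t^{w_1}z_1,\dots,t^{w_c}z_c,x).
\]
Hence $\psi=\phi\circ\lambda(t)$ maps $Y_0$ birationally onto $Y_0'$. It is an isomorphism in
codimension one, under which a relatively ample bundle corresponds to a relatively ample bundle.
So it is an isomorphism.
\end{proof}

\subsection{Degenerations with trivial monodromy}

Let $C$ be a smooth algebraic curve and let $0\in C$. Consider a projective algebraic family of
polarized log symplectic manifolds $(Y_t,D_t)$ over $C\setminus0$. Let $\Delta\subset C$ be an
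analytic disc around $0$, and let $\cU^*=\bigcup_{t\in\Delta^*}U_t$. We assume that the
monodromy of $H^*(U_t,\Q)$ over $\Delta^*$ is trivial, and we identify all these groups with
$\sH$.

\begin{theorem}\label{thm:inertia}
Let $\zeta$ be a root of unity. Suppose that there is a holomorphic map
$\gamma:\Delta\to\sH^2_\C$ such that
\[
\gamma(t)\in F^2H^2(U_t,\C)\ \text{ for }t\neq0,\qquad\gamma(0)^n\ne0,\qquad
\gamma(\zeta t)=\gamma(t).
\]
Then for small $t\neq0$ there is an isomorphism of polarized pairs
$(Y_t,D_t)\cong(Y_{\zeta t},D_{\zeta t})$ which induces the identity of $\sH^2$.
\end{theorem}

We first choose a model. We may make a base change, replacing $\zeta$ by one of its roots. So we
may assume that the family extends to a projective semistable model $(\cW,\cD_\cW)$ over $C$
\cite{KKMS73}. By \ref{app:steenbrink}, $\gamma$ is the class of a form
$\sigma\in H^0(\cK^2_\cW)$ over $\Delta$, and $\sigma^n$ generates the module of relative log
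volume forms.

Over $C\setminus0$ the divisor $K_\cW+\cD_\cW$ is relatively trivial, and every stratum of
$\cD_\cW$ dominates $C$. By \cite[Theorem 1.1]{HX13}, such a pair has a good minimal model over
$C$, and it is reached by a minimal model program with scaling. Call the result $(\cY,\cD)$ and
put $\cB=\cD+Y_0$. The family over $C\setminus0$ has not changed. Since $W_0$ is relatively
trivial, the program is also one for $K_\cW+\cD_\cW+W_0$. Hence $\cY$ is $\Q$-factorial,
$(\cY,\cB)$ is dlt, and $Y_0$ is reduced. In particular $\cY$ has rational singularities, $Y_0$
is Cohen--Macaulay, and the strata of $\cB$ are normal \cite{Kol13}.

The divisor of $\sigma^n$ on $\cY$ is vertical and nef, so it is a multiple of $Y_0$. The
multiple is zero, because $\cY$ and $\cW$ have the same relative log volume forms. Thus
$K_\cY+\cB\sim0$ near $Y_0$, and $\sigma$ is a nondegenerate relative log form on the snc locus
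of $(\cY,\cB)$.

The proof of Theorem \ref{thm:inertia} uses three lemmas. The argument for the first is adapted
from \cite[\S4]{NXY19}.

\begin{lemma}\label{lem:snc}
Let $(V,\cB)$ be a dlt pair such that $\cB$ is reduced, its components are $\Q$-Cartier, and
$K_V+\cB$ is Cartier. If the smallest stratum through a point $y$ is smooth at $y$, then
$(V,\cB)$ is snc at $y$.
\end{lemma}

\begin{proof}
We count $V$ as a stratum and use induction on the number of components through $y$. Let $B_1$
be one of them. The different on $B_1$ is an integral divisor. By the classification of dlt
surface germs, $V$ is smooth at the codimension one points of $B_1$, and the different is
$(\cB-B_1)|_{B_1}$. By induction, $(B_1,(\cB-B_1)|_{B_1})$ is snc at $y$.

Take the index one cover of the divisor $B_1$ at $y$. The preimage of $B_1$ is normal, because
$(V,B_1)$ is plt. It has a single point over $y$, and it is \'etale in codimension one over the
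smooth variety $B_1$. By purity the cover has degree one. So $B_1$ is Cartier, $V$ is smooth at
$y$, and $\cB$ is snc there.
\end{proof}

\begin{lemma}\label{lem:model}
There are a closed subvariety $Z\subset Y_0$ of codimension at least three and a proper map
$\pi:\cX\to\cY\setminus Z$ over $\Delta$ with the following properties.
\begin{enumerate}
\item $Z$ is disjoint from the snc locus of $(\cY,\cB)$, and $\pi$ is an isomorphism over this
locus.
\item $\cX$ is a semistable model, and $\sigma$ is nondegenerate on $\cX$.
\item Every automorphism of $Y_0$ which preserves the strata preserves $Z$.
\item Every automorphism of $\cY$ over $t\mapsto\zeta t$ which preserves the strata and $\sigma$
lifts to $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $y\in Y_0$ a \emph{Du Val point} if it lies on only one component of $\cB$ and
\[
(Y_0,y)\cong(\C^2/\Pi\times\C^{2n-2},0)
\]
for a finite group $1\ne\Pi\subset\mathrm{SL}_2$. Let $Z$ be the Zariski closure of the set of
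points which are neither snc points nor Du Val points. By Lemma \ref{lem:snc}, such a point is a
singular point of its smallest stratum. If that stratum is not a component of $Y_0$, then its
singular locus has codimension at least three in $Y_0$. If it is a component, then it has
canonical singularities there, and these are Du Val points outside codimension three
\cite{Rei80}. This gives the bound on $Z$, and (3) is clear.

Let $y$ be a Du Val point. The form $\sigma$ pulls back to a $\Pi$-invariant symplectic form on
$\C^{2n}$. So the coordinates $x_j$ on the factor $\C^{2n-2}$ have an invertible matrix of
Poisson brackets at $y$. The bracket defined by $\sigma$ extends to $\cO_\cY$ by normality.
Extend the $x_j$ to $\cY$. Their Hamiltonian flows identify a neighbourhood of $y$ with an open
subset of $\cV\times\C^{2n-2}$, where $\cV=\{x=0\}\to\Delta$ is a smoothing of $\C^2/\Pi$. The
restriction of $\sigma$ generates the relative canonical sheaf of $\cV$.

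Let $R\subset H_2(V_t,\Z)$ be the root system of vanishing cycles, and $\mathfrak h$ its Cartan
algebra. For $\rho\in R$ put
\[
P_\rho(t)=\int_\rho\sigma=\langle\gamma(t),\rho\rangle\in\C\{t\}.
\]
We claim that $P_\rho\ne0$. After a base change $t=s^e$, the family $\cV$ is induced by an arc
$h(s)$ from the semiuniversal family over $\mathfrak h$. That family has a simultaneous
resolution \cite{Slo80}, and a quasi-homogeneous relative volume form $\omega$ with
$\int_\rho\omega=\rho(h)$ \cite{Loo75}. Write $\sigma|_\cV=f\omega$, and extend $f$ to a unit on
the family over $\mathfrak h\times\Delta_s$. The function $\int_\rho f\omega$ of $(h,s)$
vanishes where $\rho(h)=0$, since $\rho$ is an algebraic class there. Expanding $f$ into
quasi-homogeneous terms, we see that this function is $\rho(h)$ times a unit. Finally
$\rho(h(s))\not\equiv0$, because $V_t$ is smooth for $t\ne0$. This proves the claim.

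Fix a total order on the additive group $\C\{t\}$. Then $\{\rho\mid P_\rho>0\}$ is a system of
positive roots. The local monodromy around $t=0$ is an element of the Weyl group. It preserves
the map $\rho\mapsto P_\rho$, because the monodromy on $H_2(U_t,\Q)$ is trivial. So it is the
identity, and $\cV$ has simultaneous resolutions without base change. There is exactly one for
each positive system, namely the one whose exceptional curves are the simple roots. We take the
one with $P_\rho>0$ on the exceptional curves.

These local small resolutions are locally projective, and so they are determined by the classes
of their exceptional curves in the homology of the Milnor fibre of $\cY\to\Delta$. Our rule for
these classes does not depend on the coordinates and is locally constant in $y$. Hence the
resolutions glue to a map $\pi$. It is small, so $\sigma$ extends to a nondegenerate form on
$\cX$. This gives (1) and (2). If $g$ is as in (4), then
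$P_{g\rho}(t)=P_{g\rho}(\zeta t)=P_\rho(t)$. So $g$ preserves the positive systems, and it lifts.
\end{proof}

Let $X_m\subset\cX$ and $Y_m\subset\cY$ be the subspaces $t^{m+1}=0$ for $m\geq0$, and write
$X=X_0$. We give $X_m$ the log structure induced from $\cX$. Let $\cA_m$ and $\cK_m$ be the
restrictions of $\cA_\cX$ and $\cK_\cX$ to $X_m$. They depend only on the log space $X_m$ over
$\Delta$. The space $X$ need not be compact, and the next lemma replaces Hodge theory on it.

\begin{lemma}\label{lem:cohomology}
\leavevmode
\begin{enumerate}
\item The maps $\bH^2(X,\cK_0^{\ge1})\to\bH^2(X,\cK_0)\xrightarrow{t^m}\bH^2(X,\cK_m)$ are
injective.
\item In $\bH^2(X,\cK_m)$ we have $[\sigma]=\sum\gamma_i(t)h_i$, where
$\gamma_i(\zeta t)=\gamma_i(t)$ and the $h_i$ come from $\bH^2(X,\cA_m)=\bH^2(X,\cA_0)$.
\item The map $H^2(\cU^*,\C)=\bH^2(\cX,\cA_\cX)\to\bH^2(X,\cA_0)$ is injective.
\end{enumerate}
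\end{lemma}

\begin{proof}
Choose a projective snc model $\cW'$ which dominates $\cW$ and $\cY$. Over $\cY\setminus Z$, the
models $\cW'$ and $\cX$ are dominated by a third one. So \ref{app:models} gives restriction maps
from the hypercohomology of $\cA$ and $\cK$ on $\cW$ to that on $\cX$. They are compatible with
the filtrations by degree and with reduction modulo $t^{m+1}$.

(1) We have
\[
H^1(W_0,\cO)=H^1(Y_0,\cO)=H^1(Y_0\setminus Z,\cO)=H^1(X,\cO).
\]
The outer equalities hold because $\cY$ has rational singularities. The middle one holds because
$Y_0$ is Cohen--Macaulay and $Z$ has codimension at least three \cite{Sch64}. By
\ref{app:steenbrink}, the map $\bH^1(\cK_\cW|_{W_0})\to H^1(W_0,\cO)$ is surjective. Hence so is
$\bH^1(X,\cK_0)\to H^1(X,\cO)$, and the first map in (1) is injective.

The Gauss--Manin operator $\nabla_{t\partial_t}$ acts on $\bH^*(X,\cK_m)$. It acts as zero on
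the cohomology sheaves of $\cK_0$, which are generated by products of forms $d\log z$. So it is
nilpotent on $\bH^*(X,\cK_0)$, and its only generalized eigenvalue on $\bH^*(X,t^j\cK_j)$ is
$j$. The connecting map $\bH^1(\cK_{m-1})\to\bH^2(t^m\cK_m)$ commutes with it, and therefore
vanishes. So the second map is injective.

(2) By \ref{app:steenbrink}, $\bH^2(\cW,\cK_\cW)=\sH^2\otimes\cO(\Delta)$ over $\Delta$, and
$[\sigma]=\gamma$ in this module. Since the monodromy is trivial, a basis of $\sH^2$ lifts to
classes $h_i\in H^2(\cU^*,\C)=\bH^2(\cW,\cA_\cW)$. Now restrict to $X_m$ and use \ref{app:betti}.

(3) Let $i:Y_0\to\cY$ and $j:\cU^*\to\cY$ be the inclusions, and put
$\mathcal F=i^*Rj_*\C$. By \ref{app:betti} and proper base change, our map is the restriction
$H^2(Y_0,\mathcal F)\to H^2(Y_0\setminus Z,\mathcal F)$. Since $Y_0$ is a Cartier divisor,
$\mathcal F[2n]$ lies in nonnegative perverse degrees \cite[4.1.10]{BBD82}. Hence
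$H^a_Z(Y_0,\mathcal F)=0$ for $a<2n-\dim Z$, and in particular for $a=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inertia}]
We construct compatible automorphisms $g_m$ of the log spaces $X_m$, which cover
$t\mapsto\zeta t$ and preserve $\sigma$. Then we pass from these to an automorphism of $\cY$.

\smallskip\noindent\emph{Step 1: the special fibre.}
Consider the exact sequence
\[
0\longrightarrow\cK_0^{\geq1}[-1]\xrightarrow{\ d\log t\ }\cA_0^{\geq2}\longrightarrow
\cK_0^{\geq2}\longrightarrow0 .
\]
The boundary of $\sigma$ lies in $\bH^2(\cK_0^{\ge1})$. Its image in $\bH^2(\cK_0)$ is zero,
because $[\sigma]$ comes from $\bH^2(\cA_0)$. By Lemma \ref{lem:cohomology}(1) the boundary
itself is zero. So $\sigma$ lifts to a closed form $\widetilde\sigma\in H^0(X,\cA_0^2)$.

Since $\sigma$ is nondegenerate, there is a unique log vector field $\xi$ along $X$ with
\[
\iota_\xi\widetilde\sigma=0,\qquad\iota_\xi\,d\log t=1 .
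\]
By Cartan's formula it preserves $\widetilde\sigma$. It induces a derivation of $\cO_X$, and so
a derivation of $\pi_*\cO_X=\cO_{Y_0\setminus Z}$. The latter extends across $Z$, because $Y_0$
is Cohen--Macaulay. On the compact space $Y_0$ this vector field is complete. Its flow preserves
the strata, and hence $Z$. As $\pi$ is proper, the flow on $X$ is complete too. On the line
bundles which define the log structure, $\xi$ is a linear differential equation over this flow.

So $\exp(s\xi)$ is an automorphism of the log space $X$ for every $s\in\C$, and it covers
$t\mapsto e^st$. Put $g_0=\exp(s\xi)$, where $e^s=\zeta$. It preserves $\sigma$. It is isotopic
to the identity on the Kato--Nakayama space, so by \ref{app:betti} it acts trivially on
$\bH^2(X,\cA_0)$.

\smallskip\noindent\emph{Step 2: the thickenings.}
Suppose that $g_{m-1}$ is given, where $m\geq1$. By log smoothness it has lifts $g_a$ to $X_m$
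over $t\mapsto\zeta t$, on the members of an open cover. We write
\[
g_b^*=(1+t^m\theta_{ab})g_a^*,\qquad g_a^*\sigma=\sigma+t^m\epsilon_a ,
\]
where $\theta_{ab}$ is a cocycle of relative log vector fields on $X$. Then
$o=(\iota_{\theta_{ab}}\sigma,\epsilon_a)$ is a $2$-cocycle of $\cK_0^{\geq1}$.

By Cartan's formula, the operators $t^m\iota_{\theta_{ab}}g_a^*$ are homotopies from $g_a^*$ to
$g_b^*$, both on $\cA_m$ and on $\cK_m$, and they satisfy the cocycle condition. Together with
the $g_a^*$ they define maps of \v Cech complexes, as in \cite{DI87}. So we obtain compatible
endomorphisms $\Phi$ of $\bH^2(\cA_m)$ and $\bH^2(\cK_m)$. By construction, on $\bH^2(\cK_m)$
\[
\Phi[\sigma]=[\sigma]+t^m[o],\qquad\Phi(f(t)h)=f(\zeta t)\,\Phi(h).
\]
On $\bH^2(\cA_m)=\bH^2(\cA_0)$ we have $\Phi=g_0^*=\mathrm{id}$. By Lemma
\ref{lem:cohomology}(2), it follows that $\Phi[\sigma]=[\sigma]$. By Lemma
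\ref{lem:cohomology}(1), $o$ is then a coboundary in $\cK_0^{\geq1}$. As $\sigma$ is
nondegenerate, this says that there are relative log vector fields $\theta_a$ with
\[
\theta_{ab}=\theta_b-\theta_a,\qquad\epsilon_a=d\,\iota_{\theta_a}\sigma .
\]
The maps $(1-t^m\theta_a)g_a^*$ glue to the required automorphism $g_m$.

\smallskip\noindent\emph{Step 3: convergence.}
We have $\pi_*\cO_{X_m}=\cO_{Y_m\setminus Z}$, and sections of $\cO_{Y_m}$ extend uniquely
across $Z$. So the $g_m$ define compatible automorphisms of the $Y_m$. They preserve the Poisson
bracket and each $\cD_i\cap Y_m$. Indeed this holds on the snc locus, which is dense in $Y_m$
and in $\cD_i\cap Y_m$, and these spaces have no embedded components.

Since $\cY$ and the $\cD_i$ are projective and flat over $\Delta$, the isomorphisms from $\cY$
to its pullback by $t\mapsto\zeta t$ which preserve the $\cD_i$ and the bracket are represented
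by a complex space over $\Delta$. We have constructed a formal section of this space. By Artin's
approximation theorem \cite{Art68}, there is a holomorphic section $g$ which agrees with it
modulo $t^2$. By Lemma \ref{lem:model}(4), $g$ lifts to $\cX$. Its action on the log space $X$
is determined by its action on $Y_1$, and so it equals $g_0$.

By Step 1 and Lemma \ref{lem:cohomology}(3), $g$ acts trivially on $H^2(\cU^*,\C)$. This group
surjects onto $\sH^2_\C$, so $g:U_t\to U_{\zeta t}$ induces the identity of $\sH^2$. Finally,
$\cY$ is $\Q$-factorial, so the polarization extends to a class in
$H^2(\cY,\Q)=H^2(Y_0,\Q)$ over $\Delta$. This class is fixed by $g$, because $g|_{Y_0}$ is
isotopic to the identity.
\end{proof}

\section{The Torelli theorem}\label{sec:torelli}

In this section we combine the previous two sections. We keep the notation of Section
\ref{sec:period}.

\subsection{Injectivity of the period map}

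For $s,s'\in\widetilde S$, write $s\sim s'$ if there is an isomorphism of the polarized pairs
over $s$ and $s'$ which induces the identity of $\sH^2$. By Lemma \ref{lem:harder}, this implies
$p(s)=p(s')$. Let $M=\widetilde S/\!\sim$, with the induced map $\bar p:M\to\bD$.

\begin{lemma}\label{lem:hausdorff}
The map $\bar p$ is a local homeomorphism, and $M$ is Hausdorff.
\end{lemma}

\begin{proof}
Suppose that $s\sim s'$. Near these two points the family is induced from the same Kuranishi
family. The period map of $H^2$ is injective on the base of the latter, since its differential
gives the isomorphism $\theta\mapsto\iota_\theta\sigma$. So for $x$ near $s$ and $x'$ near $s'$
we have $x\sim x'$ if and only if $p(x)=p(x')$. Together with Proposition
\ref{prop:submersion}, this shows that $\widetilde S\to M$ is open and that $\bar p$ is a local
homeomorphism.

It remains to see that the relation $\sim$ is closed. Isomorphisms of polarized pairs form a
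scheme of finite type over $S\times S$, and its closure in the Hilbert scheme of graphs is
proper over $S\times S$. Pull both back to $\widetilde S\times\widetilde S$. The condition of
inducing the identity of $\sH^2$ is open and closed on the space of isomorphisms. Therefore any
point $(s,s')$ in the closure of $\sim$ is the centre of a disc over which the two families are
related as in Proposition \ref{prop:separated}, with $\phi_t$ inducing the identity of $\sH^2$.
That proposition gives $s\sim s'$.
\end{proof}

\begin{prop}\label{prop:injective}
The map $\bar p$ is injective.
\end{prop}

\begin{proof}
By Corollary \ref{cor:algebraic}, there is a dense Zariski open subset $P^\circ\subset P$ over
which $S\to P$ is a topological fibration. Let $\bD^\circ\subset\bD$ and $M^\circ\subset M$ be
its preimages. The connected components of the fibres of $p$ form a finite covering of
$\bD^\circ$. By Lemma \ref{lem:hausdorff}, $M^\circ$ is the quotient of this covering by an open
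and closed relation. So $M^\circ\to\bD^\circ$ is a finite covering. It is connected, because
$\widetilde S$ is a connected manifold.

Since $\bD$ is simply connected, $\pi_1(\bD^\circ)$ is generated by the conjugates of small
loops around the codimension one components of $\bD\setminus\bD^\circ$. Such a loop lies in a
disc $\Delta_x\subset\bD$ whose image in $P$ is open in an algebraic curve $C_0$, transverse to
the component at $x=0$. We show that the covering is trivial over $\Delta_x^*$.

Choose an algebraic curve in $S\times_PC_0$, possibly reducible, which meets every connected
component of the general fibre. Normalize and complete it. Its branches over $x=0$ give maps
\[
s:\Delta^*\longrightarrow\widetilde S,\qquad p(s(t))=x=t^e ,
\]
whose images in $M^\circ$ cover the preimage of $\Delta_x^*$. Every point of $\bD$ is a translate
of $F$ by a ring automorphism. So the bundle $F^2\sH^2_\C$ over $\Delta_x$ has a section
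$\gamma_0$ with $\gamma_0(0)^n\ne0$. Theorem \ref{thm:inertia} applies to
$\gamma(t)=\gamma_0(t^e)$, and gives $s(t)\sim s(\zeta t)$ whenever $\zeta^e=1$. Hence each
branch descends to a section of $M^\circ$ over $\Delta_x^*$.

Thus the connected covering $M^\circ\to\bD^\circ$ has trivial monodromy, and it is bijective. If
two distinct points of $M$ had the same image, they would have disjoint neighbourhoods with the
same image. This is impossible, because $\bD^\circ$ is dense.
\end{proof}

\begin{theorem}\label{thm:torelli}
Let $\varphi:H^2(U',\C)\to H^2(U,\C)$ be a polarized parallel transport operator between log
symplectic manifolds, and suppose that $\varphi[\sigma']=[\sigma]$ for log symplectic forms
$\sigma$ and $\sigma'$. Then there is an isomorphism of polarized pairs $f:(Y,D)\to(Y',D')$ with
$f^*=\varphi$ and $f^*\sigma'=\sigma$.
\end{theorem}

\begin{proof}
Lift the path to $\widetilde S$, and let $s,s'$ be its ends. Then $[\sigma]=[\sigma']$ in
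$\sH^2_\C$, so $p(s)=p(s')$ by Lemma \ref{lem:harder}. By Proposition \ref{prop:injective},
$s\sim s'$, and this gives $f$. A logarithmic form is determined by its class, so
$f^*\sigma'=\sigma$.
\end{proof}

\begin{corollary}\label{cor:moduli}
The group $\Gamma_0$ is arithmetic. The period map is a bijection from the set of isomorphism
classes in a polarized deformation class onto a dense Zariski open subset of the
quasi-projective variety $\Gamma_0\backslash\bD$.
\end{corollary}

\begin{proof}
Two points of $S_0$ with isomorphic fibres are joined by a path over which the family is
constant. So the map is well defined. It is injective by Proposition \ref{prop:injective}. The
other assertions follow from Corollary \ref{cor:algebraic}, since a smooth morphism is open.
\end{proof}

When $H^2(Y,\cO_Y)=0$, for instance when $Y$ is rationally connected, the path need not be
polarized. The statement then has the same form as for Looijenga pairs.

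\begin{corollary}
Suppose that $H^2(Y,\cO_Y)=0$. Then Theorem \ref{thm:torelli} holds for parallel transport in
any family, provided that it carries the polarization of $Y'$ to that of $Y$.
\end{corollary}

\begin{proof}
Cut the path into finitely many pieces, each induced from a Kuranishi family over a ball. On
each ball the family is projective and the transported class $\ell$ is the class of a line
bundle. The locus where it is ample is Zariski open, so it is either empty, or dense and
connected. It is nonempty in the first ball. By openness of versality it is then nonempty in
each of the following ones. So the path can be moved into the ample locus without changing the
transport.
\end{proof}

\subsection{The multiplicative and elliptic cases}

We now compute $\bD$ in the simplest situation. Let $\Lambda$ be the lattice of integral classes
in $W_2H^2(U,\Q)$, and let $\mathbf H$ be the upper half plane.

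\begin{corollary}\label{cor:dichotomy}
Suppose that $D\neq0$ and $H^0(\Omega^2_Y(\log D))=\C\sigma$. Then one of the following holds.
\begin{enumerate}
\item $\bD=\Lambda_\C$, and the moduli space is Zariski open in a finite quotient of a torus
isogenous to $\C^\times\otimes\Lambda$.
\item $\bD=\mathbf H\times\Lambda_\C$, and the moduli space is Zariski open in a finite quotient
of a family over a modular curve, whose fibre at $\tau$ is isogenous to $E_\tau\otimes\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
The form $\sigma$ has a pole, so $h^{2,0}(Y)=0$ and $\Lambda$ has type $(1,1)$. Since
$F^2\sH^2_\C$ is a line, the quotient $\sH^2/\Lambda_\Q$ either has rank one and type $(2,2)$,
or has rank two and types $(2,1),(1,2)$. The condition in \eqref{eq:KS} is empty and
$F^1\sH^2_\C=\sH^2_\C$. So the map $\bD\to\bP(\sH^2_\C)$ given by $F^2$ is open. It is injective
by Lemma \ref{lem:harder}.

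The group $G$ acts trivially on the pieces of type $(1,1)$ and $(2,2)$, since their monodromy is
finite. In rank one it therefore acts through a subspace of $\Hom(\Q,\Lambda_\Q)$. As the orbit
is open, this is the whole space.

In rank two, $G$ acts on $\sH^2/\Lambda_\Q$ through a semisimple group which moves the line
$F^2$, and so through $\mathrm{SL}_2$. Then $G_u$ acts through $\Hom(\Q^2,\Lambda')$ for a
subspace $\Lambda'\subset\Lambda_\Q$. The image $\bar\fg$ of $\fg$ in $\mathrm{End}(\sH^2)$ is a
mixed Hodge substructure, so the orbit has dimension
$\dim\bar\fg_\C/F^0=1+\dim\Lambda'$. Hence $\Lambda'=\Lambda_\Q$. In both cases the description
of the quotient follows, because $\Gamma$ is arithmetic.
\end{proof}

\begin{remark}
We have not described the points of $\Gamma_0\backslash\bD$ outside the image of the period map.
We expect them to be periods of singular log symplectic pairs. Our results also require a smooth
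snc compactification. It would be interesting to extend them to dlt pairs, which is the natural
setting for character varieties and for nonabelian elliptic Coulomb branches.
\end{remark}

\appendix
\section{Logarithmic de Rham complexes and mixed period maps}\label{sec:appendix}

We collect here the known results used in the text.

An \emph{snc model} is a complex manifold $\cW$ with a map $f:\cW\to\Delta$ and a horizontal
divisor $\cD$, such that $(\cW,\cD)$ is relatively snc over $\Delta^*$ and
$\cB=\cD+(W_0)_{\mathrm{red}}$ is snc. It is \emph{semistable} if $W_0$ is reduced. We do not
assume that $f$ is proper. We write
\[
\cA_\cW=\Omega^\bullet_\cW(\log\cB),\qquad\cK_\cW=\cA_\cW/(d\log t\wedge\cA_\cW).
\]

\subsection{Comparison with Betti cohomology}\label{app:betti}
Let $j$ be the inclusion of $\cW\setminus\cB$ and $i$ that of $W_0$. Then
$\cA_\cW\simeq Rj_*\C$ \cite{Del71}. For $m\geq1$ the complex $t^m\cA_\cW$ is acyclic along
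$W_0$. Hence $\cA_\cW/t^m\cA_\cW\simeq i^*Rj_*\C$ for all $m\geq1$. The hypercohomology of this
complex is the cohomology of the Kato--Nakayama space of $W_0$, functorially in the log space
$W_0$ \cite{KN99}.

\subsection{Independence of the model}\label{app:models}
Let $\rho:\cW'\to\cW$ be a proper map of snc models which is an isomorphism over $\Delta^*$.
Then
\[
R\rho_*\cA^p_{\cW'}=\cA^p_\cW,\qquad R\rho_*\cK^p_{\cW'}=\cK^p_\cW .
\]
For $\cA^p$ see \cite[\S31]{MP19}. The proof reduces to a local computation for one blow-up, and
it applies in the analytic category. For $\cK^p$ use induction on $p$ and the sequences
$0\to\cK^{p-1}\to\cA^p\to\cK^p\to0$. The sheaves are flat over $\Delta$, so the same holds
modulo any power of $t$.

\subsection{Semistable families}\label{app:steenbrink}
Let $\cW$ be semistable and projective over $\Delta$. The sheaves $R^qf_*\cK^p_\cW$ and
$R^if_*\cK_\cW$ are locally free and commute with base change, and the Hodge--de Rham spectral
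sequence degenerates. The sheaf $R^if_*\cK_\cW$ is Deligne's canonical extension of the flat
bundle with fibres $H^i(U_t,\C)$ \cite{SZ85,IKN05}.

\subsection{Unobstructedness}\label{app:btt}
A projective snc pair with $K_Y+D\sim0$ has unobstructed deformations, with tangent space
$H^1(T_Y(-\log D))$ \cite{Iac13}. A triple $(Y,D,L)$, where $L$ is a line bundle, is
unobstructed as well. Indeed, as in \cite{IM19}, its deformations are those of the log
Calabi--Yau pair formed by $\bP(\cO\oplus L)$, the preimage of $D$ and the two sections. If $L$
is very ample and $H^1(L)=0$, then the flag Hilbert scheme is smooth over the deformation
functor of the triple.

\subsection{The monodromy orbit}\label{app:domain}
Consider an admissible graded-polarized variation of integral mixed Hodge structures on a smooth
connected quasi-projective variety $S$. Variations which come from geometry are of this kind
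\cite{SZ85}. Let $G$ be the identity component of the Zariski closure of the monodromy group.
Then $\fg$ is a mixed Hodge substructure of the endomorphisms of a fibre, $G_u$ is the subgroup
which acts trivially on $\gr^W$, and $G/G_u$ is semisimple. The orbit
$\bD=G(\R)^+G_u(\C)\cdot F$ is open in $G(\C)\cdot F$, and the period map of the universal cover
takes values in it \cite{And92,Kli17}. This orbit is a bundle of affine spaces over an open
orbit of a connected real semisimple group in a flag variety. So it is simply connected
\cite{Wol69}.

\subsection{Images of period maps}\label{app:bbt}
In the same situation, suppose that the monodromy group $\Gamma$ lies in a neat arithmetic group
$\Gamma_1$. This group acts freely and properly on the classifying space $\cM$. There is a
smooth partial compactification $S^+$ of $S$ over which the variation extends, and for which the
period map $S^+\to\Gamma_1\backslash\cM$ is proper. The image of $S^+$ in
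$\Gamma\backslash\cM$ is a quasi-projective variety, and the map onto it is algebraic
\cite[Theorem 1.1 and \S2]{BBT20}.

\end{document}
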